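\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HZ}{\underline H\Z}
\newcommand{\calL}{\mathcal L}
\newcommand{\calT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\rImm}{rImm}
\DeclareMathOperator{\rConf}{rConf}
\DeclareMathOperator{\hofiber}{hofiber}
\DeclareMathOperator{\tfiber}{tfiber}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\tie}{tie}
\newcommand{\rbar}{\overline{\rImm}}
\newcommand{\cbar}{\overline{\rConf}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
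\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}
\title{Strong convergence of the Taylor towers for $r$-immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{manifold calculus, Taylor tower, $r$-immersions, embeddings, convergence, general position}

\begin{abstract}
An $r$-immersion is an immersion without $r$-fold points. Arone and \v Sar\v cevi\'c found a range of dimensions in which the layers of the homological Taylor tower for $r$-immersions in $\R^n$ become highly connected. We prove that in this whole range the tower converges strongly to the homology of $r$-immersions modulo immersions, for any target manifold. We also prove that the homotopical tower converges strongly whenever $r\ge3$ and the codimension is at least two: the map $\rImm(M^m,N^n)\to T_k\rImm(M,N)$ is $(k(n-m-1)+r-m-2)$-connected. This estimate and both ranges are optimal. For $r=2$ the method proves the Goodwillie--Klein--Weiss theorem for $n-m\ge3$ without surgery or concordance theory.
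\end{abstract}

\maketitle
\tableofcontents
\parskip=4pt

\section{Introduction}

Fix an integer $r\ge2$ and smooth manifolds $M$ and $N$ of dimensions $m<n$. We assume that $M$ is the interior of a compact manifold and that $N$ has no boundary. An \emph{$r$-fold point} of a map $M\to N$ is a tuple of $r$ distinct points of $M$ with a common image. An \emph{$r$-immersion} is an immersion with no $r$-fold point. Let $\rImm(M,N)$ be the space of $r$-immersions, and let $\rbar(M,N)$ be the homotopy fiber of $\rImm(M,N)\to\Imm(M,N)$ over a chosen immersion.

Manifold calculus \cite{W1,GW} approximates a presheaf $F$ on $M$ by a tower of presheaves $T_kF$, where $T_kF$ is assembled from the values of $F$ on unions of at most $k$ discs. In the terminology of \cite{AS}, the tower \emph{converges intrinsically} at $M$ if the connectivity of $T_kF(M)\to T_{k-1}F(M)$ tends to infinity. It \emph{converges strongly} if the connectivity of $F(M)\to T_kF(M)$ does. Only the second property says that the tower computes $F(M)$. The model for such a statement is the following theorem.

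\begin{thm}[Goodwillie--Klein--Weiss \cite{GW,GK}]\label{T:GKW}
If $n-m\ge3$, the map $\Emb(M,N)\to T_k\Emb(M,N)$ is $(k(n-m-2)+1-m)$-connected for $k\ge1$.
\end{thm}

Weiss \cite{W2} proved a homological counterpart for embeddings modulo immersions when $n>2m+1$. Much less is known for $r\ge3$. Schreiner, \v Sar\v cevi\'c and Voli\'c \cite{SSV} showed that $\rImm(M,N)\to T_k\rImm(M,N)$ is $((r-1)n-rm-1)$-connected for $1\le k<r$. The convergence problem is also raised in \cite{DoT,DuT}. The closest result to ours is due to Arone and \v Sar\v cevi\'c.

\begin{thm}[{\cite[Theorem 1.2]{AS}}]\label{T:AS}
The Taylor tower of $\HZ\wedge\rbar(M,\R^n)$ converges intrinsically if
\begin{equation}\label{E:stable}
n-m\ge2\qquad\text{and}\qquad(r-1)n-rm\ge2.
\end{equation}
\end{thm}

They state the hypothesis in two cases: the second inequality when $r\le n+1$, and the first when $r\ge n+1$. In each case the other inequality follows. In \cite[Section 10]{AS} they ask whether the limit of the tower is the functor itself, whether the homotopical tower converges, and what happens for other targets. We answer these three questions. Put
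\[
c_k=\min_{1\le b\le k/r}\bigl(k(n-1)+b(r-n-1)\bigr),
\]
where $b$ runs over integers and $c_k=\infty$ for $k<r$.

\begin{thm}\label{T:stable}
Assume \eqref{E:stable}, and let $E$ be a connective spectrum, for example $\HZ$. For every $N$ and every $k\ge1$, the map
\[
E\wedge\rbar(M,N)\to T_k\bigl(E\wedge\rbar(M,N)\bigr)
\]
is $\min_{j>k}(c_j-jm)$-connected. In particular, the tower converges strongly.
\end{thm}

For the homotopical tower, the second inequality in \eqref{E:stable} can be dropped.

\begin{thm}\label{T:main}
Let $r\ge3$ and $n-m\ge2$. For every $N$ and every $k\ge1$, the map
\[
\rImm(M,N)\to T_k\rImm(M,N)
\]
is $\bigl(k(n-m-1)+r-m-2\bigr)$-connected. In particular, the tower converges strongly.
\end{thm}

\begin{rems}\leavevmode
\begin{enumerate}
\item For $m>0$ neither range can be enlarged, and the estimate in Theorem~\ref{T:main} cannot be improved. See Proposition~\ref{P:sharp}.
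\item Theorem~\ref{T:main} includes codimension two, and it includes the dimensions in which $r$-fold points are generic.
\item For $k=r$ the connectivity is $rn-(r+1)m-2$. This may be compared with the $r$-fold Whitney trick, which removes $r$-fold intersections of distinct cells. That trick is available when $rn\ge(r+1)m+3$ \cite{MW,Sk}, and for isolated intersections in codimension two when $r\ge3$ \cite{AMSW}.
\item The proof of Theorem~\ref{T:main} does not use Theorem~\ref{T:GKW}. It works whenever
\begin{equation}\label{E:codim}
n-m\ge3,\qquad\text{or}\qquad n-m=2\ \text{ and }\ r\ge3,
\end{equation}
and so it gives another proof of that theorem.
\end{enumerate}
\end{rems}

We now outline the proofs. Restriction maps between spaces of $r$-immersions are not fibrations, so the usual arguments for embeddings do not apply. We regard these spaces as open subsets of one space of immersions, and filter that space by the pattern of $r$-fold points. This gives Theorem~\ref{T:stable}. Applied to the partition lattice, it also gives the connectivity of the homotopical layers. The filtration is in the spirit of Vassiliev's work on discriminants \cite{V} and of the topology of subspace arrangements \cite{ZZ,BW}. The poset of joins that we use is the lcm-lattice of \cite{GPW}.

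The main work is to identify the limit of the homotopical tower. A point high in the tower gives a family of immersions $\phi_u$, depending on many parameters, each of which is an $r$-immersion on part of $M$. We look for an $r$-immersion close to $x\mapsto\phi_{u(x)}(x)$, replacing the parameters by functions of $x$ one at a time. Each replacement removes one class of $r$-fold points and creates no essentially new ones. An $r$-fold point that survives the process forces a large connected system of coincidences in the original family, and a generic family has no such system.

This construction draws on the removal of singularities of Gromov and Eliashberg \cite{GE,Gr} and on sunny collapsing, as used in \cite{G1}. Our way of counting coincidences was suggested by Hrushovski's predimension \cite{Hr}.

\subsubsection*{Organization of the paper}
Section~\ref{S:prereq} contains background and a criterion for convergence. Section~\ref{S:lattice} treats diagrams of open subsets, and Section~\ref{S:conf} applies this to $r$-configuration spaces. The geometric argument occupies Sections~\ref{S:local} and~\ref{S:remove}, which do not depend on the preceding two. The main theorems are proved in Section~\ref{S:conv} and shown to be sharp in Section~\ref{S:sharp}. Section~\ref{S:further} lists some open questions.

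\section{Prerequisites}\label{S:prereq}

\subsection{Manifold calculus}
We write $\underline k=\{1,\dots,k\}$. A spectrum is \emph{$c$-connective} if its homotopy groups vanish below degree $c$. Thus a cube of spectra is $c$-cartesian exactly when its total fiber is $c$-connective. For an unpointed space $Y$, we let $\Sigma^\infty Y$ be the fiber of $\Sigma^\infty Y_+\to\Sigma^\infty S^0$, and $E\wedge Y=E\wedge\Sigma^\infty Y$.

Our presheaves take isotopy equivalences to equivalences. As in \cite[Section 2]{AS}, we make them good by taming. This changes neither their towers nor their values on interiors of compact manifolds. For a compact manifold $W$ we write $F(W)$ for the value on its interior. Restriction to the interior is an equivalence for immersions and for $r$-immersions, so this causes no ambiguity.

\begin{prop}[{\cite[Sections 6, 8, 9]{W1}}]\label{P:layers}
Let $F$ be a good presheaf of spaces or spectra on $M$. Then $T_kF$ is polynomial of degree $\le k$ and agrees with $F$ on unions of at most $k$ discs. A homotopy fiber of $T_kF(M)\to T_{k-1}F(M)$ is a space of sections, prescribed near the fat diagonal, of a fibration over the space of $k$-element subsets of $M$. The fibers of this fibration are total fibers of the cubes $S\mapsto F(\coprod_SD^m)$, $S\subset\underline k$. If these cubes are $c$-cartesian, then $T_kF(M)\to T_{k-1}F(M)$ is $(c-km)$-connected.
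\end{prop}

\subsection{A criterion for convergence}\label{SS:criterion}
Let $W$ be a compact $m$-manifold whose interior is open in $M$. Suppose it has a handle decomposition with top index $q\ge1$. Choose open round discs $O_1,O_2,\dots$ with disjoint closures in the interior of $D^q$. Let $A_i\subset W$ be the union, over all $q$-handles, of the sets $O_i\times D^{m-q}$. Put
\[
W_S=W\setminus\bigcup_{i\in S}A_i,\qquad Q_kF(W)=\holim_{\emptyset\ne S\subset\underline k}F(W_S).
\]
For finite nonempty $S$, the manifold $W_S$ has a handle decomposition with indices less than $q$. The next lemma is a form of the handle induction in \cite{GW}.

\begin{lemma}\label{L:criterion}
If $F(W)\to\holim_kQ_kF(W)$ is an equivalence for every such $W$, then $F(M)\to T_\infty F(M)$ is an equivalence.
\end{lemma}

\begin{proof}
Since $T_jF$ is polynomial, $T_jF(W)\to Q_kT_jF(W)$ is an equivalence for $k>j$. Hence each $T_jF$ satisfies the hypothesis, and so does $T_\infty F$. The map $F\to T_\infty F$ is an equivalence on finite unions of discs. Now use induction on $q$.
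\end{proof}

Let $X=\Imm(W,N)$. For closed $K\subset W$, let $X(K)\subset X$ be the open set of immersions with no $r$-fold point contained in $K$. By Smale--Hirsch theory \cite{H}, the restrictions $X\to\Imm(W_S,N)$ are Serre fibrations and $\Imm(-,N)$ is polynomial of degree $\le1$. The first fact makes $X(W_S)$ the homotopy pullback of $\rImm(W_S,N)\to\Imm(W_S,N)\leftarrow X$. Consequently there are natural equivalences
\begin{align}
\rbar(W_S,N)&\simeq\hofiber\bigl(X(W_S)\to X\bigr),\label{E:model1}\\
Q_k\rImm(W,N)&\simeq\holim_{\emptyset\ne S\subset\underline k}X(W_S)\qquad(k\ge2).\label{E:model2}
\end{align}
The right side of \eqref{E:model2} is the space of maps $\phi\colon\Delta^{k-1}\to X$ with $\phi_t\in X(W_{\supp t})$ for all $t$.

\subsection{Families and general position}
Let $B$ be a compact convex polytope and $W$ a compact manifold. A \emph{family over $B$} is a smooth map $f\colon B\times W\to N$ such that every $f_b$ is an immersion. We fix Riemannian metrics, and call two families \emph{close} if their members are uniformly $C^1$-close. Let $Z(f)\subset(B\times W)^r$ be the set of $r$-fold points of the members of $f$.

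The members of $f$, and of all families close to it, are injective on balls of a fixed radius. It follows that $Z(f)$ is compact, and that $Z(f')$ lies in any given neighborhood of $Z(f)$ once $f'$ is close enough to $f$.

We use multijet transversality in the following form. It follows from Sard's theorem, because the values of a map at distinct points can be varied independently; compare \cite[Chapter II, \S4]{GG}.

\begin{lemma}\label{L:gp}
Let $T,Y,Z$ be manifolds, and let $(v_i,y_i)\colon Z\to T\times Y$, $1\le i\le e$, be smooth maps such that $v_1(z),\dots,v_e(z)$ are distinct for every $z$. For a residual set of smooth maps $g\colon T\to Y$ in the strong topology, the equations $g(v_i(z))=y_i(z)$ define a submanifold of $Z$ of codimension $e\dim Y$. It is empty if $e\dim Y>\dim Z$.
\end{lemma}

The word \emph{generic} will refer to countably many conditions of this kind. On a manifold with corners, we impose them after extending the maps to a slightly larger open manifold.

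\section{Diagrams of open subsets}\label{S:lattice}

Let $\calL$ be a finite lattice with greatest element $\hat1$. For a contravariant functor $D$ from $\calL$ to spectra or pointed spaces, put
\[
\tfiber D=\hofiber\Bigl(D(\hat1)\to\holim_{\lambda<\hat1}D(\lambda)\Bigr).
\]
Given a spectrum $E$ and an upward closed set $U\subset\calL$, let $E[U]$ be the diagram that is constantly $E$ on $U$ and trivial elsewhere. We write $E[\mu]$ when $U=\{\lambda:\lambda\ge\mu\}$. This diagram is right Kan extended from the object $\mu$. So its total fiber is $E$ if $\mu=\hat1$ and is trivial otherwise. Also
\begin{equation}\label{E:smash}
E[\mu]\wedge E'[\mu']\simeq(E\wedge E')[\mu\vee\mu'].
\end{equation}

\begin{defin}
Let $w\colon\calL\to\Z\cup\{\infty\}$. A diagram of spectra has \emph{weight $w$} if it is built by finitely many extensions from diagrams $E[\mu]$ in which $E$ is $w(\mu)$-connective.
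\end{defin}

Such a diagram has $w(\hat1)$-connective total fiber.

We say that a subset $Y$ of a metric space $X$ has \emph{codimension at least $s$} if every map $D^j\to X$ with $j<s$ can be moved off $Y$ by an arbitrarily small homotopy. In that case every pair of open sets $(O,O')$ with $O\setminus O'\subset Y$ is $(s-1)$-connected.

\begin{lemma}\label{L:weight}
Let $X$ be a pointed metric space. Let $X_\lambda$, $\lambda\in\calL$, be open subsets with $X_\mu\subset X_\lambda$ for $\lambda\le\mu$. Put $\bar X_\lambda=\hofiber(X_\lambda\to X)$ and $U(x)=\{\lambda:x\notin X_\lambda\}$. Suppose that for every nonempty sequence $g_1,\dots,g_p$ in $\calL$ with strictly increasing partial joins, the set
\[
\{x: g_1,\dots,g_p\text{ are minimal elements of }U(x)\}
\]
has codimension at least $p+w(g_1\vee\dots\vee g_p)$. Then $\lambda\mapsto\Sigma^\infty\bar X_\lambda$ has weight $w$.
\end{lemma}

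\begin{proof}
List the upward closed subsets of $\calL$ as $U_0=\emptyset,U_1,U_2,\dots$, in order of size. The sets $O_i=\{x:U(x)\in\{U_0,\dots,U_i\}\}$ are open. We use a bar for preimages in the contractible space of based paths in $X$. Let $D_i(\lambda)$ be the suspension spectrum of the homotopy cofiber of $(\bar O_i\cap\bar X_\lambda)_+\to(\bar O_i)_+$. Then $D_0$ is trivial, and the last $D_i$ is the suspension of the diagram in the statement.

If $\lambda\in U_i$, then $O_i\cap X_\lambda\subset O_{i-1}$. If $\lambda\notin U_i$, then $O_i=O_{i-1}\cup(O_i\cap X_\lambda)$. By excision, the cofiber of $D_{i-1}\to D_i$ is therefore $E_i[U_i]$, where $E_i$ is the suspension spectrum of the homotopy cofiber of $(\bar O_{i-1})_+\to(\bar O_i)_+$.

Let $J$ be the poset of joins of nonempty sets of minimal elements of $U_i$. The poset $J_{\le\lambda}$ has a greatest element if $\lambda\in U_i$ and is empty otherwise. Thus
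\begin{equation}\label{E:J}
E_i[U_i](\lambda)\simeq\Map(|J_{\le\lambda}|_+,E_i).
\end{equation}
The skeleta of $|J|$ build $\Sigma^{-1}E_i[U_i]$ from one copy of $\Sigma^{-p}E_i[\mu_p]$ for each chain $\mu_1<\dots<\mu_p$ in $J$.

Given such a chain, list the minimal elements of $U_i$ below $\mu_1$, then those below $\mu_2$, and so on. Discard those that do not increase the join. At least $p$ remain, and their join is $\mu_p$. So $O_i\setminus O_{i-1}$ has codimension at least $p+w(\mu_p)$. Pulling back along the path fibration preserves the connectivity of a pair. Hence $\Sigma^{-p}E_i$ is $w(\mu_p)$-connective.
\end{proof}

\section{Connectivity of the cube of $r$-configuration spaces}\label{S:conf}

Let $\rConf(S,N)\subset N^S$ be the space of configurations in which no $r$ points coincide. Fix any point of $N^k$. For $S\subset\underline k$, let $\cbar(S)$ be the corresponding homotopy fiber of $\rConf(S,N)\to N^S$. For $N=\R^n$ the next lemma is proved in \cite{AS2}.

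\begin{lemma}\label{L:discs}
Evaluation at the centers gives an equivalence $\rbar(\coprod_SD^m,N)\to\cbar(S)$.
\end{lemma}

\begin{proof}
Let $Y_\eps$ be the open set of immersions of $\coprod_SD^m$ with no $r$-fold point in the concentric closed discs of radius $\eps$. Shrinking the discs shows that $Y_1\subset Y_\eps$ is an equivalence. Since immersions are locally injective, $\bigcup_{\eps>0}Y_\eps$ is the preimage of $\rConf(S,N)$ under evaluation. Finally, evaluation is a fibration.
\end{proof}

Put
\[
\gamma_k=\begin{cases}(k-1)(n-1)+r-2&\text{if }r\ge3,\\(k-1)(n-2)+1&\text{if }r=2.\end{cases}
\]
Part (a) below extends \cite[Theorem 1.4]{AS} from $\R^n$ to all targets.

\begin{prop}\label{P:conf}
Let $k\ge2$ and $n\ge2$.
\begin{enumerate}
\item[(a)] The cube $S\mapsto\Sigma^\infty\cbar(S)$ is $c_k$-cartesian.
\item[(b)] If $(r-1)n\ge3$, the cubes $S\mapsto\cbar(S)$ and $S\mapsto\rImm(\coprod_SD^m,N)$ are $\gamma_k$-cartesian.
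\end{enumerate}
\end{prop}

\begin{proof}
Let $\calL$ be the lattice of partitions of $\underline k$, ordered from fine to coarse. Take $X=N^k$ and $X_\lambda=\prod_{S\in\lambda}\rConf(S,N)$, so that $\bar X_\lambda=\prod_{S\in\lambda}\cbar(S)$. Let $\rk\mu$ be $k$ minus the number of blocks of $\mu$, and let $b(\mu)$ be the number of blocks that are not singletons. Let $\Pi$ be the poset of partitions with $b(\mu)\ge1$ in which each of these blocks has at least $r$ elements. Define
\[
w(\mu)=(n-1)\rk\mu+(r-2)b(\mu)\quad\text{for }\mu\in\Pi,
\]
and $w(\mu)=\infty$ otherwise.

The minimal elements of $U(x)$ correspond to the sets of $r$ equal coordinates of $x$. If $g_1,\dots,g_p$ are among them and have join $\mu$, then $\mu\in\Pi$, and $x$ lies on a diagonal of codimension $n\rk\mu$. The number $\rk\mu-(r-2)b(\mu)$ is the sum of $|S|-r+1$ over the blocks $S$ that are not singletons. It is positive and strictly increasing on $\Pi$. So it is at least $p$ if the partial joins increase strictly. By Lemma~\ref{L:weight}, the diagram $\Sigma^\infty\bar X_\lambda$ has weight $w$.

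(a) Let $\lambda_S$ be the finest partition in which $S$ lies in one block. Our cube is the restriction of this diagram along $S\mapsto\lambda_S$. The diagram $E[\mu]$ restricts to $E[T]$, where $T$ is the union of the blocks of $\mu$ that are not singletons. Only partitions without singletons contribute to the total fiber. For these, $w(\mu)=k(n-1)+b(\mu)(r-n-1)\ge c_k$.

(b) We first claim that, compatibly with the maps from $\cbar(\underline k)$,
\begin{equation}\label{E:compare}
\holim_{\lambda<\hat1}\bar X_\lambda\simeq\holim_{S\subsetneq\underline k}\cbar(S).
\end{equation}
Consider pairs $(\lambda,S)$ in which $\lambda<\hat1$ and $S$ is a block of $\lambda$, ordered componentwise. Form the homotopy limit of $\cbar(S)$ over this poset. The pairs with first entry $\le\lambda$ form a disjoint union of posets with greatest elements $(\lambda,S)$, $S\in\lambda$. This identifies the homotopy limit with the left side. The pairs whose second entry contains a given nonempty proper subset $S$ have the least element $(\lambda_S,S)$. By cofinality, and because $\cbar(\emptyset)$ is a point, the homotopy limit is also the right side.

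The spaces $\bar X_\lambda$ are simply connected, since $(r-1)n\ge3$. Base them using a point of $\bar X_{\hat1}$. We apply the Goodwillie tower of the identity \cite{G2,G3,J}. For simply connected $Y$, the map $Y\to P_jY$ is at least $j$-connected. Also $P_0Y=*$, and there are natural fibration sequences
\[
P_jY\to P_{j-1}Y\to\Omega^\infty\Sigma\mathbb D_jY,\qquad\mathbb D_jY=(\partial_j\wedge Y^{\wedge j})_{h\Sigma_j},
\]
where $\partial_j$ is a wedge of spheres of dimension $1-j$.

If $\mu_1\vee\dots\vee\mu_j=\hat1$, then $\sum\rk\mu_i\ge k-1$. This gives
\[
1+\sum_{i=1}^j\bigl(w(\mu_i)-1\bigr)\ge\gamma_k.
\]
Total fibers of spectra commute with homotopy orbits and with smashing by $\partial_j$. So \eqref{E:smash} shows that $\tfiber\mathbb D_j\bar X$ is $\gamma_k$-connective for all $j$. By induction, $P_j\bar X_{\hat1}\to\holim_{\lambda<\hat1}P_j\bar X_\lambda$ is $\gamma_k$-connected. Taking $j$ large and using \eqref{E:compare} proves the assertion for the first cube. The same fibration sequences show that
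\begin{equation}\label{E:onto}
\pi_{\gamma_k}\tfiber\bar X\to\pi_{\gamma_k}\tfiber\Sigma^\infty\bar X\quad\text{is onto,}
\end{equation}
which we will use in Section~\ref{S:sharp}.

The second cube maps to the cartesian cube $S\mapsto\Imm(\coprod_SD^m,N)$. By Lemma~\ref{L:discs}, the cube of homotopy fibers over every basepoint is $\gamma_k$-cartesian. Hence so is the second cube.
\end{proof}

\section{Localizing a regular homotopy}\label{S:local}

In this section and the next, $W$ is a compact $m$-manifold and we assume \eqref{E:codim}. The following lemma runs a regular homotopy to its end on a given set $C$. Up to a small error, it moves only points that are linked to $C$ by a short chain of intersecting trajectories. It is essential that the bound on the length of the chain depends only on dimensions.

\begin{lemma}\label{L:local}
Let $H$ be a family over $B\times I$, let $C\subset B\times W$ be compact, and let $\eps>0$. There are a family $g$ over $B$ and a smooth function $\rho\colon B\times W\to I$, with graph $\Gamma(b,x)=(b,\rho(b,x),x)$, that have the following properties.
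\begin{enumerate}
\item[(a)] The maps $g$ and $H\circ\Gamma$ are uniformly within $\eps$, and $\Gamma(Z(g))$ lies in the $\eps$-neighborhood of $Z(H)$.
\item[(b)] $\rho=1$ on $C$.
\item[(c)] If $\rho(b,x)>0$, there are $b'\in B$, points $x_0,\dots,x_j\in W$ with $j\le2(\dim B+m)+1$, and times $s_i,s_i'\in I$, such that $(b',x_0)$ is within $\eps$ of $(b,x)$, $(b',x_j)\in C$, and
\[
d\bigl(H(b',s_i,x_{i-1}),H(b',s_i',x_i)\bigr)<\eps\qquad(1\le i\le j).
\]
\item[(d)] If $\rho(b,-)=0$, then $g_b$ is within $\eps$ of $H_{b,0}$ in the $C^1$ metric.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: moving along one vector field at a time.}
At each point $H(b,s,x)$, the tangent space of $N$ has a basis of vectors lying outside $dH_{b,s}(T_xW)$. Using a partition of unity, write
\[
\partial_sH(b,s,x)=\sum_i\alpha_i(b,s,x)\,\xi_i(H(b,s,x)).
\]
Here the $\xi_i$ are finitely many compactly supported vector fields on $N$, and $\xi_i$ lies outside $dH_{b,s}(T_xW)$ on the support of $\alpha_i$.

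For fixed $(b,x)$ this is an ordinary differential equation in $s$. Divide $I$ into intervals $[s_j,s_j+\tau]$. On each of them, follow the fields $\xi_i$ in turn, for the times $\tau\alpha_i(b,s_j,x)$. This is the Lie--Trotter approximation. As $\tau\to0$ it converges uniformly to $H$, together with its derivatives in $x$.

Fix a small $\tau$, and number all the moves $a=1,\dots,\nu$. Write $\xi_a$ for the field and $\beta_a(b,x)$ for the time in move $a$. Starting from $f_0(b,x)=H(b,0,x)$, the flows define
\[
\kappa_a(b,x,w)=\mathrm{Fl}^{\xi_a}_w(f_{a-1}(b,x)),\qquad f_a(b,x)=\kappa_a(b,x,\beta_a(b,x)).
\]
Choose a smooth monotone function $\zeta\colon I\to I$ that is $0$ near $0$, is $1$ near $1$, and is strictly increasing where $0<\zeta<1$. Put
\[
H'(b,s,x)=\kappa_a\bigl(b,x,\zeta(\nu s-a+1)\beta_a(b,x)\bigr)\qquad\text{for }\tfrac{a-1}\nu\le s\le\tfrac a\nu.
\]
For small $\tau$ this is a family, as close to $H$ as we wish. Moreover, $(x,w)\mapsto\kappa_a(b,x,w)$ is an immersion wherever $(b,x)\in\supp\beta_a$ and $w$ lies between $0$ and $\beta_a(b,x)$.

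These properties survive two small perturbations, which we now make. First we make $f_0$ generic, and define $\kappa_a$ and $f_a$ by the same formulas. Then we make the maps $\kappa_a$ jointly generic on the disjoint union of the open sets
\[
T_a=\{(b,x,w):w\text{ is strictly between }0\text{ and }\beta_a(b,x)\}.
\]
The second perturbation is taken so small in the strong topology that it extends smoothly by the old map outside $T_a$. It does not change the $f_a$.

Near any point, $H'$ is either independent of $s$, or has the form $\kappa_a(b,x,w(b,s,x))$ with $\kappa_a(b,-,-)$ an immersion. This has two consequences.
\begin{enumerate}
\item[(I)] For every smooth $\rho$, the map $H'\circ\Gamma$ is a family over $B$.
\item[(II)] Every point of $B\times I\times W$ has a neighborhood in which $H'(b,s,x)=H'(b,s',x')$ implies $x=x'$.
\end{enumerate}

\emph{Step 2: chains of trajectories are short.}
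For fixed $b$, the \emph{trajectory} of $x$ is the path $H'(b,-,x)$. Each time $s$ determines a \emph{position} over $x$. This is either a \emph{vertex} $a\in\{0,\dots,\nu\}$, with image $f_a(b,x)$, or an \emph{interior position} $(b,x,w)\in T_a$, with image $\kappa_a(b,x,w)$. An interior position occurs at only one time.

Let $r'=2$ if $n-m\ge3$, and $r'=3$ if $n-m=2$. Thus $r'\le r$. Consider the triples $(b,x,x')$ for which $x$ and $x'$ belong to a set of $r'$ distinct points whose trajectories have a common point. Let $R$ be the closure of this set, regarded as a relation on $B\times W$. We claim that a shortest $R$-chain $x_0,\dots,x_j$ between two points satisfies
\begin{equation}\label{E:short}
j\le2(\dim B+m)+1.
\end{equation}

The $x_i$ are distinct. For each $i$ there are positions over $x_{i-1}$ and $x_i$ with the same image. We call them the $i$th \emph{link}. If $n-m=2$ and $i$ is even, we choose instead a link of one of the following kinds, in each case with all images equal:
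\begin{enumerate}
\item positions over $x_{i-1}$, $x_i$ and a third point $z_i$ that is $R$-related to both;
\item positions over $x_{i-1}$ and $x_i$, at least one of which is a vertex;
\item three distinct interior positions, two over one of $x_{i-1},x_i$ and one over the other.
\end{enumerate}
To find such a link, take a limit of triples of distinct points whose trajectories meet, together with the meeting times. If the three limit points are distinct, we get the first kind. Otherwise the third point tends to $x_{i-1}$ or $x_i$. By (II), the two limiting times at that point differ, and we get the second or third kind.

Since the chain is shortest, no $z_i$ lies on it. Also $z_i\ne z_{i'}$ for $i'\ge i+2$, as otherwise $x_{i-1},z_i,x_{i'}$ would be a shortcut. Consecutive links share no position, as otherwise the trajectories of $x_{i-1},x_i,x_{i+1}$ would have a common point. So all the positions involved are distinct.

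We now apply Lemma~\ref{L:gp} to the equations given by the links. The equations between vertices can be indexed by the edges of a forest on distinct points of $W$. Each $f_a(b,x)$ is the image of $f_0(b,x)$ under a diffeomorphism of $N$ that depends only on $(a,b,x)$. Hence these equations have the expected codimension for generic $f_0$. The other equations prescribe the images of distinct interior positions. They have the expected codimension for generic $\kappa_a$.

There are $\dim B+m$ parameters for $(b,x_0)$. An ordinary link adds one point of $W$, at most two interior coordinates, and $n$ equations. So it contributes at most $m+2-n$ to the dimension. This is at most $-1$ if $n-m\ge3$, and is $0$ if $n-m=2$. In the latter case the three special kinds contribute at most $2m+3-2n$, $m+1-n$ and $m+3-2n$, each of which is at most $-1$. Therefore $\dim B+m-\lfloor j/2\rfloor\ge0$, which proves \eqref{E:short}.

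\emph{Step 3: the function $\rho$.}
By \eqref{E:short}, the equivalence relation generated by $R$ is closed. So the quotient of $B\times W$ is compact Hausdorff. Let $\hat C$ be the saturation of $C$. Urysohn's lemma gives a continuous $R$-invariant function $\rho_0\colon B\times W\to I$ that equals $1$ near $C$ and has support in the open $\eps$-neighborhood of $\hat C$. Let $\rho$ be a smooth uniform approximation with these last two properties, and put $g=H'\circ\Gamma$. This is a family by (I). If $H'$ is close enough to $H$, then (b), (c), (d) and the first part of (a) hold.

For the rest of (a), let $\rho$ tend to $\rho_0$, and consider a convergent sequence of $r$-fold points of the corresponding families $g$. The points in each tuple are pairwise $R$-related, so $\rho_0$ takes one value on them. Their $\rho$-values therefore have a common limit. By (II) the limit points in $W$ are distinct. So the images of the tuples under $\Gamma$ converge to an element of $Z(H')$. By compactness, $\Gamma(Z(g))$ lies in any given neighborhood of $Z(H')$ when $\rho$ is close enough to $\rho_0$. Since $Z(H')$ can be taken arbitrarily near $Z(H)$, this finishes the proof.
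\end{proof}

\section{Removing $r$-fold points}\label{S:remove}

We keep the notation $X=\Imm(W,N)$ and $X(K)$ from Section~\ref{SS:criterion}.

\begin{thm}\label{T:remove}
Assume \eqref{E:codim}. Let $A_1,\dots,A_k\subset W$ be disjoint open sets, let $P$ be a compact convex polytope, and let $K\subset P\times W$ be closed, with slices $K_p$. Let $\phi\colon P\times\Delta^{k-1}\to X$ be a continuous map such that
\[
\phi_{p,t}\in X\Bigl(K_p\setminus\bigcup_{t_l>0}A_l\Bigr)\qquad\text{for all }p,t.
\]
Let $P'\subset P$ be a closed set over which $\phi_{p,t}$ is independent of $t$ and lies in $X(K_p)$. If $k>2(m+\dim P)$, there is a continuous map $\psi\colon P\to X$ that agrees with $\phi$ over $P'$ and has $\psi_p\in X(K_p)$ for all $p$.
\end{thm}

\subsection{Coloring the $r$-fold points}
Parametrize the simplex by $u\in I^{k-1}$, using
\[
t_l(u)=u_{l-1}\prod_{a=l}^{k-1}(1-u_a),\qquad u_0=1.
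\]
We regard $\phi$ as a map on $V=P\times I^{k-1}\times W$. Let $u_{>l}$ be the vector obtained from $u$ by setting $u_1,\dots,u_l$ equal to zero.

Choose a compact neighborhood $P''$ of $P'$ over which every $\phi_{p,u}$ lies in $X(K_p)$. It is enough to find $\psi$ with $\psi_p\in X(K_p)$ that is arbitrarily $C^1$-close to $\phi_{p,0}$ over $P''$. Interpolation along short geodesics of $N$ then gives equality over $P'$. The conditions on $r$-fold points are open, so we may now assume that $\phi$ is smooth, and we may perturb it.

Let $Z_K\subset Z(\phi)$ be the compact set of $r$-fold points contained in $K$. Choose continuous functions $\chi_l\ge0$ on $W$ that are positive exactly on $A_l$, and put $h_0=\sum_lt_l(u)\chi_l(x)$. By hypothesis and compactness, there is $\alpha>0$ such that every tuple in $Z_K$ has a point at which $h_0>3\alpha$. Choose a smooth function $h\colon V\to\R$ within $\alpha$ of $h_0$. After a small perturbation, we may assume that the pair $(\phi,h)\colon V\to N\times\R$ is generic.

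A \emph{leader} of a tuple is a point of it at which $h$ is largest. At a leader of a tuple in $Z_K$ we have $h_0\ge\alpha$. Let $\Sigma_l\subset Z_K$ be the set of tuples with a leader whose $W$-coordinate lies in $A_l$. We say that they have \emph{color} $l$; a tuple may have several colors. The sets $\Sigma_1,\dots,\Sigma_k$ are compact and cover $Z_K$. On $\Sigma_l$ we have $t_l>0$, and hence
\begin{equation}\label{E:color}
u_{l-1}>0\quad(\text{if }l>1),\qquad u_l<1\quad(\text{if }l<k).
\end{equation}

\subsection{A dimension count}
Call two points of $V$ \emph{adjacent} if they have the same $W$-coordinate or the same image under $\phi$.

\begin{lemma}\label{L:count}
Let $\calT\subset V$ be a finite set lying over one point of $P$. Suppose that
\begin{enumerate}
\item $\calT$ is connected under adjacency;
\item $\calT$ contains a tuple of color $k$;
\item whenever $v\in\calT$ and $u_l(v)>0$, the set $\calT$ contains a tuple of color $l$ with the same $u_{>l}$ as $v$.
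\end{enumerate}
Then $k\le2(m+\dim P)$.
\end{lemma}

\begin{proof}
Divide $\calT$ into \emph{fibers} $Y$, according to the value of $\phi$. Divide each fiber into \emph{groups} $G$, according to the value of $u$. Every colored tuple lies in one group. A point that is alone in its fiber can be deleted without affecting the hypotheses, because its neighbors are adjacent to each other. So we assume that $|Y|\ge2$ for every $Y$. By (2), (3) and \eqref{E:color}, all $k$ colors occur in $\calT$.

Put $e=\sum_Y(|Y|-1)$. By connectedness, the points of $\calT$ have at most $e+1$ different $W$-coordinates. Let $\col G$ be the number of colors of tuples in $G$, and let $\tie G=|G|-|h(G)|$.

Next we count the parameters in the $u$-coordinates. A \emph{tail} is a nonzero vector of the form $u_{>l}(v)$, with $v\in\calT$ and $l\ge0$. Every nonzero coordinate of every $u(v)$ is the first nonzero coordinate of a tail. So one real parameter per tail describes all the vectors $u(v)$. A tail is either the vector $u$ of a group, or can be written as $u_{>l}(v)$ with $u_l(v)>0$. In the second case, (3) shows that it equals $u_{>l}(G)$ for a group $G$ in which color $l$ occurs. Hence there are at most $\sum_G(1+\col G)$ tails.

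The fibers impose $ne$ equations on $\phi$, and the groups impose $\sum_G\tie G$ equations on $h$. They concern distinct points of $V$, and there are countably many possible patterns. Lemma~\ref{L:gp} gives
\[
0\le\dim P+m(e+1)+\sum_G(1+\col G)-ne-\sum_G\tie G.
\]
Equivalently, $\sum_Y\delta(Y)\le m+\dim P$, where
\[
\delta(Y)=(n-m)(|Y|-1)-\sum_{G\subset Y}(1+\col G-\tie G).
\]

Suppose $\col G>0$, and list the points of $G$ in order of increasing $h$. A leader is either in place $r$ or later, or is tied with the point in place $r$. Different colors have different leaders. Thus $\col G\le|G|-r+1+\tie G$, and the term of $G$ in $\delta(Y)$ is at most $|G|-r+2$. If $\col G=0$, that term is at most $1\le|G|$.

It follows that $\delta(Y)\ge2(|Y|-1)-|Y|\ge0$ for every fiber. If $Y$ contains a colored tuple, then \eqref{E:codim} gives
\[
\delta(Y)\ge(n-m-1)(|Y|-1)+r-3\ge|Y|/2.
\]
These fibers together contain leaders of all $k$ colors. So $k/2\le m+\dim P$.
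\end{proof}

\subsection{Eliminating the parameters}

\begin{proof}[Proof of Theorem~\ref{T:remove}]
Let $\eta>0$ be small, and let $\Sigma_l^\eta$ be the closed $\eta$-neighborhood of $\Sigma_l$ in $V^r$. By \eqref{E:color}, we may assume that $u_l<1$ at all points of tuples in $\Sigma_l^\eta$, for $l<k$. Let $O\subset V^r$ be the union of the interiors of the $\Sigma_l^\eta$ and the set of tuples not contained in $K$. This is an open neighborhood of $Z(\phi)$.

Let $B_l=P\times I^{k-1-l}$, with coordinates $p,u_{l+1},\dots,u_{k-1}$. For $0\le l\le k-1$ we construct a family $\phi_l$ over $B_l$, and a section $\theta_l\colon B_l\times W\to V$ of the projection, such that
\begin{equation}\label{E:induction}
d(\phi_l,\phi\circ\theta_l)<\eta,\qquad\theta_l(Z(\phi_l))\subset O\setminus(\Sigma_1^\eta\cup\dots\cup\Sigma_l^\eta).
\end{equation}
Start with $\phi_0=\phi$ and $\theta_0=\mathrm{id}$.

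For the inductive step, regard $\phi_{l-1}$ as a family over $B_l\times I$, with time $u_l$. Choose $\eps<\eta$. Take all points of tuples $\sigma\in Z(\phi_{l-1})$ with $\theta_{l-1}(\sigma)\in\Sigma_l^{2\eta}$, and project them to $B_l\times W$. Let $C$ be the closed $\eps$-neighborhood of the resulting set. Apply Lemma~\ref{L:local}, and put $\phi_l=g$ and $\theta_l=\theta_{l-1}\circ\Gamma$.

The map $\theta_{l-1}$ is uniformly continuous, and $\eps$ is chosen after it. So for small $\eps$, part (a) of the lemma gives all of \eqref{E:induction} except the avoidance of $\Sigma_l^\eta$. Suppose that $\sigma'\in Z(\phi_l)$ and $\theta_l(\sigma')\in\Sigma_l^\eta$. Then $\Gamma(\sigma')$ is within $\eps$ of some $\sigma\in Z(\phi_{l-1})$, and $\theta_{l-1}(\sigma)\in\Sigma_l^{2\eta}$ if $\eps$ is small. The points of $\sigma'$ therefore lie in $C$. So $u_l=1$ on $\theta_l(\sigma')$, a contradiction. This completes the construction.

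The set $Z_K$ has no points over $P''$. For small $\eta$, part (c) shows that each function $\rho$ vanishes over $P''$. By (d), $\phi_{k-1}$ is then within $k\eta$ of $\phi_{p,0}$ over $P''$ in the $C^1$ metric. We are done if, for arbitrarily small $\eta$, the family $\phi_{k-1}$ has no $r$-fold point in $K$.

Suppose this fails, and carry out the construction for a sequence $\eta\to0$. The maps $\phi$ and $h$ stay fixed. Let $\Lambda_l\subset V$ be the set of subsequential limits of points chosen from the images of the maps $\theta_l$. Then $\Lambda_l\subset\Lambda_{l-1}$. By \eqref{E:induction}, $\theta_{k-1}$ sends the remaining $r$-fold points in $K$ into $\Sigma_k^\eta$. Hence $\Lambda_{k-1}$ contains a tuple of color $k$. We also have the following.
\begin{enumerate}
\item[$(*)$] If $v\in\Lambda_l$ and $u_l(v)>0$, then a finite sequence of successively adjacent points joins $v$ to a tuple of color $l$. The sequence and the tuple lie in $\Lambda_{l-1}$ and have the same $p$ and $u_{>l}$ as $v$.
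\end{enumerate}
Indeed, $v$ is a limit of points $\theta_l(b,x)$ with $\rho(b,x)>0$. For each of them, Lemma~\ref{L:local}(c) supplies the points
\[
\theta_{l-1}(b',s_1,x_0),\ \theta_{l-1}(b',s_1',x_1),\ \theta_{l-1}(b',s_2,x_1),\ \dots,\ \theta_{l-1}(b',s_j',x_j).
\]
Put $\theta_l(b,x)$ at the start of this list. Since $(b',x_j)\in C$, we can end the list with a point of a tuple in $\theta_{l-1}(Z(\phi_{l-1}))\cap\Sigma_l^{2\eta}$. Up to errors of at most $3\eta$, consecutive points are adjacent, and all points have the same $p$ and $u_{>l}$. The length is bounded independently of $\eta$. Passing to a convergent subsequence proves $(*)$.

Now build a finite set $\calT$ in rounds $l=k-1,\dots,1$, starting with a tuple of color $k$ in $\Lambda_{k-1}$. Before round $l$, all points lie in $\Lambda_l$. In round $l$, for each of these points with $u_l>0$, adjoin the sequence and tuple given by $(*)$.

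The resulting set lies over one point of $P$ and satisfies (1) and (2) of Lemma~\ref{L:count}. To check (3), let $u_l(v)>0$. If $v$ was present before round $l$ or was added in that round, then that round supplies the required tuple. If $v$ was added in a round $l'<l$, it has the same $u_l$ and $u_{>l}$ as a point from an earlier round, and we use induction. Lemma~\ref{L:count} now contradicts $k>2(m+\dim P)$.
\end{proof}

\section{Convergence results}\label{S:conv}

Let $W$, $A_i$ and $X$ be as in Section~\ref{SS:criterion}.

\begin{proof}[Proof of Theorem~\ref{T:stable}]
We apply Lemma~\ref{L:weight} to the lattice of subsets $T\subset\underline k$, with $X_T=X(W_{\underline k\setminus T})$. If $g$ is minimal in $U(f)$, then $f$ has an $r$-fold point that meets exactly the sets $A_i$ with $i\in g$.

Suppose that $g_1,\dots,g_p$ are minimal, with strictly increasing partial unions and total union $T$. Choose corresponding $r$-fold points. Each contains a point that is not in the earlier ones. Group all their points by image, obtaining sets of sizes $l_1,\dots,l_b\ge r$. Then
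\[
\sum l_a\ge|T|,\qquad p\le\sum(l_a-r+1).
\]
By Lemma~\ref{L:gp}, immersions with multiple points of these sizes have codimension at least $\sum((l_a-1)n-l_am)$. All possible lists of sizes can be treated at once. By \eqref{E:stable}, this codimension exceeds $p$ by at least
\[
\sum_a\bigl((r-1)n-rm-1+(l_a-r)(n-m-1)\bigr)\ge\sum_a(l_a-r+1)\ge|T|/r.
\]
So we may take $w(T)=\lceil|T|/r\rceil$. By \eqref{E:model1}, the cube $S\mapsto\Sigma^\infty\rbar(W_S,N)$ is $\lceil k/r\rceil$-cartesian. It remains so after smashing with $E$.

Lemma~\ref{L:criterion} now identifies $E\wedge\rbar(M,N)$ with the limit of its tower. By Lemma~\ref{L:discs} and Propositions~\ref{P:conf}(a) and~\ref{P:layers}, the map from stage $j$ to stage $j-1$ is $(c_j-jm)$-connected. The last displayed estimate also gives $c_j-jm\ge j/r$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We assume only \eqref{E:codim}. Write $Q_k$ for the right side of \eqref{E:model2}. It contains $X(W)=\rImm(W,N)$ as the constant maps. We claim that if $k>2(m+j+l)$, then every map of pairs
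\[
\phi\colon(I^j,\partial I^j)\to(Q_{l+k},X(W))
\]
can be deformed into $X(W)$, relative to the boundary, after restriction to $Q_l$.

Let $P$ be the polytope of pairs $(z,a)\in I^j\times\R^l_{\ge0}$ with $|a|=\sum a_i\le1$. Define
\[
\phi'_{(z,a),t}=\phi(z)\bigl(a,(1-|a|)t\bigr),\qquad t\in\Delta^{k-1}.
\]
Put $K_{(z,a)}=W$ if $z\in\partial I^j$, and $K_{(z,a)}=W_{\supp a}$ otherwise. These are the slices of a closed set. Let $P'$ be the set where $z\in\partial I^j$ or $|a|=1$. Theorem~\ref{T:remove} applies to $\phi'$ and the sets $A_{l+1},\dots,A_{l+k}$, and gives a map $\psi$. As $s$ decreases from $1$ to $0$, the maps
\[
z\mapsto\bigl(a\mapsto\psi_{(z,sa)}\bigr),\qquad a\in\Delta^{l-1},
\]
form the required deformation.

Fix a point of $\holim_kQ_k$, and let $\Phi_k$ be the corresponding homotopy fiber of $X(W)\to Q_k$. The claim for $j=0$ shows that every $\Phi_l$ is nonempty. For $j\ge1$ and $k>2(m+j+l)$, it shows that every map $S^{j-1}\to\Phi_{l+k}$ becomes nullhomotopic in $\Phi_l$. So the towers of components and of homotopy groups of the $\Phi_k$ are pro-trivial. By the Milnor sequence, $\holim_k\Phi_k$ is weakly contractible. Hence $X(W)\to\holim_kQ_k$ is an equivalence.

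By Lemma~\ref{L:criterion}, $\rImm(M,N)$ is the limit of its tower. By Propositions~\ref{P:conf}(b) and~\ref{P:layers}, the map from stage $j$ to stage $j-1$ is $(\gamma_j-jm)$-connected for $j\ge2$. These numbers increase strictly with $j$. So the map to stage $k$ is $(\gamma_{k+1}-(k+1)m)$-connected. For $r\ge3$ this number is $k(n-m-1)+r-m-2$. For $r=2$ it is the number in Theorem~\ref{T:GKW}.
\end{proof}

\section{Sharpness of the results}\label{S:sharp}

Let $0<m<n$ and $N=\R^n$. Put $M_1=\coprod_rS^m$ and $M_2=S^m\sqcup\coprod_{r-1}\R^m$, and use embeddings as basepoints.

\begin{prop}\label{P:sharp}\leavevmode
\begin{enumerate}
\item[(a)] For $M_1$, the estimate in Theorem~\ref{T:main} is best possible for every $k\ge r-1$ for which it is nonnegative.
\item[(b)] If $r\ge3$ and $n=m+1$, the tower of $\rImm(-,\R^n)$ does not converge intrinsically at $M_2$.
\item[(c)] If \eqref{E:stable} fails, the tower of $\HZ\wedge\rbar(-,\R^n)$ does not converge intrinsically at $M_2$.
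\end{enumerate}
\end{prop}

\begin{proof}
Let $k\ge r$. Consider the factor of the $k$th layer in which $k-r+1$ points lie on one sphere and one point lies in each other component. By Proposition~\ref{P:layers}, it is equivalent to a space of compactly supported sections over a $d$-manifold. Here $d=km$ for $M_1$, and $d=(k-r+1)m$ for $M_2$. If the fiber is $(c-1)$-connected, obstruction theory identifies $\pi_{c-d}$ of this factor with $H^d_c(-;\pi_c)$. For spaces we require $c\ge d$. This group is nonzero if the coefficient system maps onto the constant system $\Z/2$. It thus suffices to find a $\Sigma_{k-r+1}$-invariant surjection from the bottom homotopy group of the total fiber to $\Z/2$.

Use the notation from the proof of Proposition~\ref{P:conf}, and let $Y=\tfiber\Sigma^\infty\bar X$, taken over the partition lattice. In the proof of Lemma~\ref{L:weight}, only the thin diagonal of $(\R^n)^k$ contributes to $Y$, and for it $J=\Pi$. So \eqref{E:J} gives
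\[
Y\simeq\Sigma^{-1}\Map\bigl(|\Pi|/|\Pi\setminus\hat1|,\Sigma^\infty S^{n(k-1)}\bigr).
\]
The complex $|\Pi|$ has dimension $k-r$. Hence for $r\ge3$,
\[
\pi_{\gamma_k}Y\otimes\Z/2\cong H^{k-r}(|\Pi|,|\Pi\setminus\hat1|;\Z/2).
\]
The partitions $\lambda_S$ with $S\supsetneq\{1,\dots,r-1\}$ span a $\Sigma_{k-r+1}$-invariant subpair $(D^{k-r},S^{k-r-1})$. Restriction to it is onto in the top degree. This gives an invariant surjection $\pi_{\gamma_k}Y\to\Z/2$. By \eqref{E:compare} and \eqref{E:onto}, the $k$th homotopical layer has nontrivial homotopy in degree $\gamma_k-d$ whenever this is nonnegative.

For $M_1$, the map from stage $k$ to stage $k-1$ is therefore not $(\gamma_k-km+1)$-connected. Theorem~\ref{T:main} makes the map to stage $k$ at least that connected, which proves (a). For $M_2$ and $n=m+1$, the degree is $(r-2)n$ for every $k$, which proves (b).

For (c) we use \cite[Section 4 and Lemma 7.2]{AS}. The cohomology of the total fiber of $S\mapsto\Sigma^\infty\rConf(S,\R^n)$ is finitely generated and free. It is the sum of the Goresky--MacPherson summands indexed by the partitions in $\Pi$ without singletons, and these summands are natural for subarrangements.

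Suppose $r>n+1$, so that $n=m+1$. The map from $Y$ to this total fiber is onto on $\pi_{\gamma_k}$, by the proof of Proposition~\ref{P:conf}(a). Only the summand of $\hat1$ contributes in that degree. So the two finitely generated groups are isomorphic, and the surjection is an isomorphism. The argument for (b) now applies.

Suppose $r\le n+1$, so that $(r-1)n-rm\le1$, and take $k=jr$. Each partition $\lambda$ into $j$ blocks of size $r$ has $X_\lambda\simeq(S^{(r-1)n-1})^j$. The top class of this space has degree $c_k$ and pulls back to a generator of the summand of $\lambda$. The sum of these classes modulo $2$ is nonzero and $\Sigma_k$-invariant. So the $k$th layer at $M_2$ has nontrivial homotopy in degree
\[
c_k-d=j\bigl((r-1)n-rm-1\bigr)+(r-1)m\le(r-1)m.\qedhere
\]
\end{proof}

\section{Further questions}\label{S:further}

1. Proposition~\ref{P:sharp} rules out strong convergence in the remaining dimensions, but it does not identify the limits of the towers there. Which invariants of plane curves without triple points are detected by $T_\infty\rImm(S^1,\R^2)$ for $r=3$?

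2. We have not imposed boundary conditions. A relative form of Theorem~\ref{T:remove} would turn the deloopings of towers in \cite{DuT} into deloopings of the spaces of long $r$-immersions themselves.

3. The proof of Lemma~\ref{L:local} uses local injectivity of immersions. Does it have an analogue for link maps, or for maps that avoid other multisingularities?

\begin{thebibliography}{AMSW}

\bibitem[A\v S22]{AS2} G. Arone and F. \v Sar\v cevi\'c, \emph{The space of $r$-immersions of a union of discs in $\R^n$}, arXiv:2212.09809.

\bibitem[A\v S24]{AS} G. Arone and F. \v Sar\v cevi\'c, \emph{Intrinsic convergence of the homological Taylor tower for $r$-immersions in $\R^n$}, Homology Homotopy Appl. 26 (2024), no. 2, 163--192; arXiv:2301.03131.

\bibitem[AMSW]{AMSW} S. Avvakumov, I. Mabillard, A. Skopenkov and U. Wagner, \emph{Eliminating higher-multiplicity intersections, III. Codimension 2}, arXiv:1511.03501.

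\bibitem[BW95]{BW} A. Bj\"orner and V. Welker, \emph{The homology of ``$k$-equal'' manifolds and related partition lattices}, Adv. Math. 110 (1995).

\bibitem[DoT15]{DoT} N. Dobrinskaya and V. Turchin, \emph{Homology of non-$k$-overlapping discs}, Homology Homotopy Appl. 17 (2015), no. 2, 261--290.

\bibitem[DuT17]{DuT} J. Ducoulombier and V. Turchin, \emph{Delooping the functor calculus tower}, arXiv:1708.02203.

\bibitem[GPW99]{GPW} V. Gasharov, I. Peeva and V. Welker, \emph{The lcm-lattice in monomial resolutions}, Math. Res. Lett. 6 (1999).

\bibitem[GG73]{GG} M. Golubitsky and V. Guillemin, \emph{Stable mappings and their singularities}, Springer, 1973.

\bibitem[Goo90]{G1} T. Goodwillie, \emph{A multiple disjunction lemma for smooth concordance embeddings}, Mem. Amer. Math. Soc. 86 (1990).

\bibitem[Goo92]{G2} T. Goodwillie, \emph{Calculus II: Analytic functors}, $K$-Theory 5 (1991/92), 295--332.

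\bibitem[Goo03]{G3} T. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003).

\bibitem[GK15]{GK} T. Goodwillie and J. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).

\bibitem[GW99]{GW} T. Goodwillie and M. Weiss, \emph{Embeddings from the point of view of immersion theory: Part II}, Geom. Topol. 3 (1999), 103--118.

\bibitem[Gro86]{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[GE71]{GE} M. Gromov and Y. Eliashberg, \emph{Removal of singularities of smooth mappings}, Math. USSR Izv. 5 (1971).

\bibitem[Hir59]{H} M. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. 93 (1959).

\bibitem[Hru93]{Hr} E. Hrushovski, \emph{A new strongly minimal set}, Ann. Pure Appl. Logic 62 (1993).

\bibitem[Joh95]{J} B. Johnson, \emph{The derivatives of homotopy theory}, Trans. Amer. Math. Soc. 347 (1995).

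\bibitem[MW16]{MW} I. Mabillard and U. Wagner, \emph{Eliminating higher-multiplicity intersections, II. The deleted product criterion in the $r$-metastable range}, arXiv:1601.00876.

\bibitem[S\v SV20]{SSV} B. Schreiner, F. \v Sar\v cevi\'c and I. Voli\'c, \emph{Low stages of the Taylor tower for $r$-immersions}, Involve 13 (2020), 51--75.

\bibitem[Sko17]{Sk} A. Skopenkov, \emph{Eliminating higher-multiplicity intersections in the metastable dimension range}, arXiv:1704.00143.

\bibitem[Vas92]{V} V. Vassiliev, \emph{Complements of discriminants of smooth maps: topology and applications}, Amer. Math. Soc., 1992.

\bibitem[Wei99]{W1} M. Weiss, \emph{Embeddings from the point of view of immersion theory: Part I}, Geom. Topol. 3 (1999), 67--101.

\bibitem[Wei04]{W2} M. Weiss, \emph{Homology of spaces of smooth embeddings}, Q. J. Math. 55 (2004).

\bibitem[Z\v Z93]{ZZ} G. Ziegler and R. \v Zivaljevi\'c, \emph{Homotopy types of subspace arrangements via diagrams of spaces}, Math. Ann. 295 (1993).

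\end{thebibliography}
\end{document}
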